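# The time-dependent Gross–Pitaevskii equation at positive temperature and for hard spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ bosons in the Gross–Pitaevskii regime, prepared in the interacting Gibbs state of a harmonic trap at a temperature comparable to the critical one. We prove that, after the trap is switched off, the condensate follows the time-dependent Gross–Pitaevskii equation and the thermal cloud expands freely. The result holds in trace norm for the one-particle density matrix, on every bounded time interval. It covers every radially nonincreasing pair potential with finite scattering length, including hard spheres. For states with bounded energy per particle, we derive the equation for every nonnegative radial potential with finite scattering length.

## 1. Introduction

### 1.1 Previous results

In the basic experiment on Bose–Einstein condensation, a dilute gas is cooled below its critical temperature in a harmonic trap and then released. Three lines of work address parts of this experiment.

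*Dynamics at zero temperature.* Erdős, Schlein and Yau [ESY] derived the time-dependent Gross–Pitaevskii (GP) equation. Quantitative versions are due to Pickl [P], Benedikter, de Oliveira and Schlein [BOS], and Brennecke and Schlein [BS]. Brennecke and Kroschinsky [BK] obtained the optimal rate for compactly supported potentials in $L^1$. These results require complete condensation, energy $O(N)$, and an integrable potential.

*Equilibrium at positive temperature.* Deuchert, Seiringer and Yngvason [DSY] determined the free energy and the one-particle density matrix of the harmonically trapped gas in the GP regime. Its energy is of order $N^{4/3}$, and a positive fraction of the particles lies outside the condensate.

*Dynamics at positive temperature.* Caporaletti, Deuchert and Schlein [CDS] treated regular mean-field interactions, with an explicit rate. Their initial states are perturbations of quasi-free states. At temperatures comparable to the critical one they need a trap $|x|^s$ with $s\le 3/2$, which excludes the harmonic trap.

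We treat the dynamics in the GP regime, starting from the interacting Gibbs state of the harmonic trap. To our knowledge, this is the first derivation of the GP dynamics in the presence of a macroscopic thermal cloud, and the first for hard spheres at any temperature.

### 1.2 Setting

Let $v:\mathbb R^3\to[0,\infty]$ be radial, measurable, and integrable outside some ball. Its scattering length $a$ is given by
$$8\pi a=\inf\Big\{\int 2|\nabla f|^2+v|f|^2:\ 1-f\in\dot H^1(\mathbb R^3)\Big\}.$$
On $\mathcal H_n=L^2_{\rm sym}(\mathbb R^{3n})$ write $\widehat K=\sum_{j\le n}K_j$ for a one-body operator $K$, and put
$$V=\sum_{i<j\le n}v_N(x_i-x_j),\qquad v_N(x)=N^2v(Nx).$$
The dynamics is generated by
$$H(t)=\widehat{L(t)}+V,\qquad L(t)=-\Delta+\kappa|x|^2+W(t,x).$$
Here $\kappa=0$ (trap off) or $\kappa=1$ (trap on), and $W\in C_c^\infty(\mathbb R\times\mathbb R^3;\mathbb R)$ is an optional stirring potential. The Hamiltonian is defined by its closed quadratic form, on the closure of the form domain.

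Let $\Gamma_N(t)$ be the evolution of a state $\Gamma_N$ on $\mathcal H_N$. Let $\gamma_N(t)$ be its one-particle density matrix, with trace $N$. The GP equation is
$$i\partial_tu=L(t)u+8\pi a|u|^2u. \tag{1}$$
It is globally well posed in its energy space, which is $H^1$ if $\kappa=0$ and $\{u\in H^1:xu\in L^2\}$ if $\kappa=1$ [C]. We denote the flow by $\mathrm{GP}_t$, and put $U_t=e^{-it(-\Delta+\kappa|x|^2)}$.

Let $h=-\Delta+|x|^2$ and $T_c=2(N/\zeta(3))^{1/3}$. We consider temperatures $T=T_N>0$ with $T/T_c\to\lambda\in[0,\infty)$, and put $g=(1-\lambda^3)_+$. The ideal thermal cloud and its free energy are
$$\gamma_{\rm th}=\frac1{e^{(h+\sigma)/T}-1},\qquad F_{\rm id}=-\sigma N+T\operatorname{Tr}\log\big(1-e^{-(h+\sigma)/T}\big),$$
where $\sigma\ge0$ is the smallest number with $\operatorname{Tr}\gamma_{\rm th}\le N$. Since $\operatorname{Tr}e^{-\tau h}=(2\sinh\tau)^{-3}$, we have $\operatorname{Tr}\gamma_{\rm th}=(1-g)N+o(N)$. Also $\|\gamma_{\rm th}\|\le T$.

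We work under one of two hypotheses. Here $S$ is the von Neumann entropy.

**(F)** Either $\kappa=1$, or $\kappa=0$ and $v$ is radially nonincreasing. The states $\Gamma_N$ have finite energy, and
$$\operatorname{Tr}(\widehat h+V)\Gamma_N-TS(\Gamma_N)\le F_{\rm id}+CN .$$

**(E)** $\kappa=0$ and $\operatorname{Tr}(-\widehat\Delta+V)\Gamma_N\le CN$.

### 1.3 Results

**Theorem 1 (positive temperature).** *Assume (F), and that $\gamma_N(0)/N\to|\varphi\rangle\langle\varphi|$ in the weak operator topology. Then $\varphi$ lies in the energy space and $\|\varphi\|^2=g$. With $\varphi_t=\mathrm{GP}_t(\varphi)$, for every $t_*<\infty$,*
$$\lim_{N\to\infty}\ \sup_{0\le t\le t_*}\frac1N\Big\|\gamma_N(t)-N|\varphi_t\rangle\langle\varphi_t|-U_t\gamma_{\rm th}U_t^*\Big\|_{\rm tr}=0 .$$

**Corollary (Gibbs states).** *Let $0<\lambda<\infty$, and let $\kappa,v$ be as in (F). Theorem 1 applies to $\Gamma_N=e^{-(\widehat h+V)/T}/\operatorname{Tr}e^{-(\widehat h+V)/T}$, with $\varphi$ the minimizer of $\langle u,hu\rangle+4\pi a\int|u|^4$ subject to $\|u\|^2=g$.*

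*Proof.* By [DSY, Theorem 1.1], $\gamma_N(0)/N\to|\varphi\rangle\langle\varphi|$ in operator norm, and the free energy exceeds that of the canonical ideal gas by $O(N)$. The canonical and grand canonical ideal free energies differ by $O(T\log N)$ [DSY, Appendix A]. The grand canonical one is the maximum over $\sigma>-3$ of the expression defining $F_{\rm id}$, while $F_{\rm id}$ is the maximum over $\sigma\ge0$. These differ by at most $3N$. ∎

**Theorem 2 (bounded energy per particle, arbitrary $v$).** *Assume (E), and that $\gamma_N(0)/N\to|\varphi\rangle\langle\varphi|$ weakly with $\|\varphi\|=1$. Then $\varphi\in H^1$, and $\gamma_N(t)/N\to|\varphi_t\rangle\langle\varphi_t|$ in trace norm, locally uniformly in $t\ge0$.*

Both theorems follow from a statement that assumes no condensation. Let $\mathfrak B$ be the closed unit ball of $L^2(\mathbb R^3)$ with the weak topology; it is compact and metrizable. Let $\Gamma^{(k)}$ be the partial trace of $\Gamma$ over all but $k$ particles. Write $\Gamma_N\rightsquigarrow\mu$ if $\mu$ is a phase-invariant Borel measure on $\mathfrak B$ and
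$$\operatorname{Tr}K\Gamma_N^{(k)}\to\int\langle u^{\otimes k},Ku^{\otimes k}\rangle\,d\mu(u)\qquad\text{for all $k\ge0$ and all compact }K .$$
By the weak quantum de Finetti theorem [AN, LNR], every sequence $\Gamma_N\ge0$ with $\operatorname{Tr}\Gamma_N\le1$ has a subsequence that converges in this sense.

**Theorem 3.** *Assume (F) or (E), and that $\Gamma_N\rightsquigarrow\mu_0$ along a subsequence. Then $\mu_0$ is concentrated on the energy space. Along the same subsequence, $\Gamma_N(t_N)\rightsquigarrow(\mathrm{GP}_t)_\#\mu_0$ whenever $0\le t_N\to t$.*

The proofs use compactness and give no rate. For the release at positive temperature they use both the isotropy of the trap and the monotonicity of $v$.

### 1.4 Method

1. We dress the annihilation operator with Dyson's nearest-neighbour factor [D]. Its commutator with $H$ can then be computed from a bound on the *local* energy per particle alone (Section 3). This is a many-body version of the oscillating test functions used for perforated domains [CM]. Dressed observables of other kinds appear in [P, BK].

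2. The local energy is controlled by a time-dependent free energy (Sections 4 and 5). We propagate it using conservation of entropy and the pseudo-conformal identity.

3. As in [AN], we obtain a Liouville equation for the de Finetti measure and apply a superposition principle. The energy bound only places trajectories in $L^2_tH^1_x$, which is too weak for the uniqueness argument. We therefore add an absorbing term to the $N$-body equation. It changes the state little and forces the surviving trajectories into $L^8_tH^1_x$ (Sections 5–7).

## 2. Preliminaries

Fix $t_*<\infty$. Inner products are antilinear in the first argument. Particle numbers $n\le N$ always have $N-n$ bounded, and $N$ is large.

**Regularization.** We may assume that each $\Gamma_N$ has finite rank. Indeed, normalized truncations of its spectral decomposition converge in trace norm, energy and entropy.

Next put $v^j=\min(v,j)1_{\{|x|\le j\}}$. If $v$ is radially nonincreasing, use instead
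$$v^j(x)=(1-|x|/j)_+\inf_y\big(v(y)+j|x-y|\big),$$
which is Lipschitz and radially nonincreasing. In both cases $v^j\uparrow v$ almost everywhere. The scattering lengths increase to $a$, by weak compactness of the minimizers in $\dot H^1$ and Fatou's lemma.

For fixed $N$, apply the monotone convergence theorem for forms [S]. The unitary groups with $W=0$ converge strongly on the closure of the limiting form domain, locally uniformly in time. The Dyson series extends this to $W\ne0$.

Choose $j(N)\to\infty$ so that the evolved states differ by at most $1/N$ in trace norm on $[0,t_*]$. The hypotheses persist because $v^j\le v$. From now on $v$ means $v^{j(N)}$, while $a$ remains the limiting scattering length. No constant below depends on $j(N)$.

**Forms.** Let $\mathcal Q_n$ be the form domain of $\widehat h$ in case (F), and of $-\widehat\Delta$ in case (E). The operator $H-\widehat W$ generates a strongly continuous group on $\mathcal Q_N$.

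If an operator $B$ and its adjoint preserve these domains, its commutator with $H$ is the form
$$\langle\Phi,[B,H]\psi\rangle=\langle B^*\Phi,H\psi\rangle-\langle\Phi,HB\psi\rangle .$$
The Leibniz rule holds, and $[B^*,H]=-[B,H]^*$.

For a function $\psi$ of $n$ variables, not necessarily symmetric, define the local energy norm by
$$\|\psi\|_{(R)}^2=\|\psi\|^2+\frac1n\sum_{j=1}^n\int_{|x_j|<R}|\nabla_j\psi|^2+\frac1n\langle\psi,V\psi\rangle .$$
For $\Gamma=\sum_r|\psi_r\rangle\langle\psi_r|$ put $e_R(\Gamma)=\sum_r\|\psi_r\|_{(R)}^2$.

## 3. The dressed annihilation operator

Let $f_0$ solve $-2\Delta f_0+vf_0=0$ with $f_0\to1$ at infinity. It is radial, $0\le f_0\le1$, and
$$8\pi r^2f_0'(r)=\int_{|x|<r}vf_0\le8\pi a .$$
Hence $0\le f_0'\le a/r^2$ and $f_0\ge1-a/r$.

Put $\ell=N^{-1/2}$. Define $f(x)=f_0(Nx)/f_0(N\ell)$ for $|x|\le\ell$, and $f=1$ otherwise. Let $\omega$ be the normalized surface measure on $\{|x|=\ell\}$. Green's formula gives, for $\xi\in H^1$,
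$$\int_{|x|<\ell}(2\nabla f\cdot\nabla\xi+v_Nf\xi)=\frac{c_N}N\int\xi\,d\omega,\qquad c_N=\frac{\int_{|x|<N\ell}vf_0}{f_0(N\ell)}\to8\pi a . \tag{2}$$
Taking $\xi=f$, and using the bound on $f_0'$ and the integrability of the tail of $v$, we get
$$\int_{|x|<\ell}(|\nabla f|^2+v_Nf^2)\le\frac CN,\qquad\|\nabla f\|_{6/5}\le CN^{-5/4},\qquad\tau_N:=N\int_{|x|>\ell}v_N\to0 . \tag{3}$$

For $Y=(y_1,\dots,y_{n-1})$ let $F(x,Y)=\min_jf(x-y_j)$. For $\phi\in C_c^\infty(\mathbb R^3)$ define $A(\phi),B(\phi):\mathcal H_n\to\mathcal H_{n-1}$ by
$$A(\phi)\psi(Y)=\int\overline{\phi(x)}\,\psi(x,Y)\,dx,\qquad B(\phi)\psi(Y)=\int\overline{\phi(x)}F(x,Y)\,\psi(x,Y)\,dx .$$
Thus $\sqrt n\,A(\phi)$ is the usual annihilation operator. Let $\eta_\varepsilon$ be the normalized indicator function of $\{|x|<\varepsilon\}$, and define the bounded operator
$$A_\varepsilon(\phi)\psi(Y)=\frac1{n-1}\sum_j\int\overline{\phi(x)}\,\eta_\varepsilon(x-y_j)\,\psi(x,Y)\,dx .$$

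**Lemma 4.** *Let $\operatorname{supp}\phi\subset\{|x|<R-2\}$ and $B=B(\phi)$. Constants may depend on $\phi$ and $R$.*

*(a) $\|B-A(\phi)\|\le CN^{-1/4}$. The operators $B$ and $B^*$ are bounded between the form domains. They are bounded for $\|\cdot\|_{(R)}$ uniformly in $N$.*

*(b) The commutators of $B$ with $\sum_j|x_j|^2$ and $\sum_j(x_j\cdot p_j+p_j\cdot x_j)$, where $p=-i\nabla$, are bounded uniformly in $N$.*

*(c) For $0<\varepsilon<1$,*
$$\big|\big\langle\Phi,\big([B,H(t)]-A(L(t)\phi)-8\pi aA_\varepsilon(\phi)\big)\psi\big\rangle\big|\le\big(C\varepsilon^{1/2}+o(1)\big)\|\Phi\|_{(R)}\|\psi\|_{(R)} .$$
*Here $o(1)\to0$ as $N\to\infty$ at fixed $\varepsilon$, uniformly in $t,\Phi,\psi$.*

*Proof.* Write $f_j=f(x-y_j)$, $\nabla f_j=(\nabla f)(x-y_j)$, $v_j=v_N(x-y_j)$ and $\nabla_j=\nabla_{y_j}$. Let $1_j$ indicate that $y_j$ is the point of $Y$ nearest to $x$. Almost everywhere,
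$$\nabla_xF=\sum_j1_j\nabla f_j,\qquad\nabla_jF=-1_j\nabla f_j .$$
By (3), for almost every $Y$,
$$\int(1-F)^2dx\le CN\ell^3,\qquad\int|\nabla_jF|^2dx\le\frac CN,\qquad\int\Big(|\nabla_xF|^2+\sum_jv_jF^2\Big)dx\le C. \tag{4}$$

Now $B^*\Phi$ is the symmetrization of $\phi(x)F(x,Y)\Phi(Y)$, and symmetrization does not increase the norms in question. So (a) follows from (4), the product rule and Cauchy–Schwarz in $x$.

The first commutator in (b) is $B(|x|^2\phi)$. The second is $B((x\cdot p+p\cdot x)\phi)$ plus a term in which $F$ is replaced by a constant multiple of $(x\cdot\nabla_x+\sum_jy_j\cdot\nabla_j)F$. This function is bounded by $\ell|\nabla_xF|$, so (4) gives (b).

We prove (c) with $\|\Phi\|_{(R)}=\|\psi\|_{(R)}=1$. Unlabelled integrals are over $(x,Y)$.

*Step 1: two basic estimates.* Put $s(Y)=\|\psi(\cdot,Y)\|_{H^1(|x|<R)}$. Then $\int s^2dY\le1$ and $\|\psi(\cdot,Y)\|_{L^6(|x|<R)}\le Cs(Y)$.

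Put $\chi_j=1_{\{|y_j|<R-1\}}$. It equals $1$ whenever $x\in\operatorname{supp}\phi$ and $|x-y_j|\le1$. Hölder's inequality in $x$, (3) and the symmetry of $\Phi$ give
$$\sum_j\int_{x\in\operatorname{supp}\phi}|\nabla f_j|\,|\psi|\,\big(|\Phi|+|\nabla_j\Phi|\big)\le CN^{-1/4}. \tag{5}$$

Let $d_j=\min_{l\ne j}|y_j-y_l|$. With the other variables fixed, the set $\{y_j:d_j\le3\ell\}$ has volume at most $CN\ell^3$. Hölder's and Sobolev's inequalities in $y_j$ therefore give
$$\int\chi_j1_{\{d_j\le3\ell\}}|\Phi|^2dY\le C(N\ell^3)^{2/3}=CN^{-1/3}. \tag{6}$$

*Step 2: the commutator.* The external potential contributes $B((\kappa|x|^2+W)\phi)$, in which we replace $B$ by $A$ using (a). In the remaining part, the interaction among the $y_j$ and the terms containing $\nabla_j\overline\Phi\cdot\nabla_j\psi$ cancel. This leaves
$$\langle\Phi,[B,-\widehat\Delta+V]\psi\rangle=\int\overline\Phi F\,\nabla\overline\phi\cdot\nabla_x\psi+\sum_j\int1_j\overline\phi\psi\,\nabla f_j\cdot\nabla_j\overline\Phi+\mathcal T,$$
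where
$$\mathcal T=\sum_j\int\overline\phi\,\overline\Phi\,\big[1_j\nabla f_j\cdot(\nabla_x-\nabla_j)\psi+v_jF\psi\big].$$
By (4), the first term is $\langle\Phi,A(-\Delta\phi)\psi\rangle+O(N^{-1/4})$. By (5), the second is $O(N^{-1/4})$.

Symmetry of $\psi$ gives $\sum_j\int v_j|\psi|^2\le2$. By Cauchy–Schwarz, the regions $|x-y_j|>\ell$ then contribute $O(\tau_N^{1/2})$ to $\mathcal T$. We restrict the $j$-th integral to $|x-y_j|\le\ell$.

*Step 3: particles with a close neighbour.* Let $\theta_j(Y)=\min\{1,(d_j/\ell-2)_+\}$, and insert $1=\theta_j+(1-\theta_j)$ into $\mathcal T$. Since $F\le f_j$, the part with $1-\theta_j$ is bounded by
$$C\Big(\sum_j\int_{|x|<R}\chi_j1_j|(\nabla_x-\nabla_j)\psi|^2+v_j|\psi|^2\Big)^{1/2}\Big(\sum_j\int_{|x-y_j|\le\ell}\chi_j1_{\{d_j\le3\ell\}}|\Phi|^2\big(|\nabla f_j|^2+v_jf_j^2\big)\Big)^{1/2}.$$
The second factor is $O(N^{-1/6})$ by (3) and (6).

The first factor is bounded. For $\nabla_x\psi$ use $\sum_j1_j=1$. For $\nabla_j\psi$, exchange $x$ and $y_j$ to obtain
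$$\sum_j\int\chi_j1_j|\nabla_j\psi|^2\le\int_{|x|<R}\#\{j:x\text{ is the nearest neighbour of }y_j\}\,|\nabla_x\psi|^2\le C .$$
The last inequality holds because two points with nearest neighbour $x$ subtend an angle of at least $\pi/3$ at $x$.

*Step 4: isolated particles.* If $\theta_j>0$ and $|x-y_j|\le\ell$, then $1_j=1$ and $F=f_j$. Put $\xi=\overline\phi\psi$, so that
$$\overline\phi\,(\nabla_x-\nabla_j)\psi=2\nabla_x\xi-(\nabla_x+\nabla_j)\xi-\psi\nabla\overline\phi .$$
Apply (2) to the first term together with the potential. Integrate the second term by parts, noting that $\nabla f_j$ is invariant under joint translations of $x$ and $y_j$. The part of $\mathcal T$ with $\theta_j$ becomes
$$\frac{c_N}N\sum_j\int\theta_j\overline\Phi\Big(\int\xi(y_j+z,Y)\,d\omega(z)\Big)dY+\sum_j\int\nabla f_j\cdot\big[\xi\,\nabla_j(\theta_j\overline\Phi)-\theta_j\overline\Phi\,\psi\nabla\overline\phi\big]. \tag{7}$$

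In the second sum, (5) bounds everything except the term with $\nabla_j\theta_j$. We have $|\nabla_j\theta_j|\le\ell^{-1}1_{\{2\ell\le d_j\le3\ell\}}$. Let $k(Y)\le N$ be the number of $j$ with $\chi_j=1$ and $2\ell\le d_j\le3\ell$. The corresponding balls $\{|x-y_j|<\ell\}$ are disjoint, so
$$\Big\|\sum_j\chi_j|\nabla f_j||\nabla_j\theta_j|\Big\|_{L^{6/5}_x}\le CN^{-3/4}k^{5/6}\le CN^{-5/12}k^{1/2}.$$
By (6), $\int k|\Phi|^2dY\le CN^{2/3}$. The term in question is therefore at most
$$CN^{-5/12}\int k^{1/2}|\Phi|\,s\,dY\le CN^{-1/12}.$$

*Step 5: smoothing.* Let $\ell\le\varepsilon$. By Newton's theorem, $\omega-\eta_\varepsilon=-\operatorname{div}\mathbf e$ with $|\mathbf e(x)|\le C(|x|+\ell)^{-2}1_{\{|x|\le\varepsilon\}}$. Hence
$$\|\mathbf e\|_2^2\le\frac C\ell,\qquad\int|\mathbf e(x-y)|\,|\mathbf e(x-y')|\,dx\le\frac{C\,1_{\{|y-y'|\le2\varepsilon\}}}{|y-y'|}\le\frac{C\varepsilon}{|y-y'|^2}.$$
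Replacing $\omega$ by $\eta_\varepsilon$ in the first sum of (7) costs at most
$$C\int|\Phi|\,s\,\Big\|\frac1N\sum_j\chi_j|\mathbf e(\cdot-y_j)|\Big\|_2dY\le C\Big(\frac1{N\ell}+\varepsilon\int\frac{\chi_1|\Phi|^2}{|y_1-y_2|^2}\,dY\Big)^{1/2}\le C(N^{-1/4}+\varepsilon^{1/2}).$$
The last step is Hardy's inequality in $y_1$, with a smooth cutoff to $|y_1|<R$.

Finally, replacing $\theta_j$ by $1$ costs $C\|\eta_\varepsilon\|_2N^{-1/6}$, by (6). What remains is $c_N\frac{n-1}N\langle\Phi,A_\varepsilon(\phi)\psi\rangle$. Since $c_N\to8\pi a$, this proves (c). ∎

## 4. What the free energy controls

Let $P_E=1(h\le E)$ and $Q_E=1-P_E$.

**Lemma 5.** *Let $\Gamma$ be a state on $\mathcal H_n$, $n\le N$, whose one-particle density matrix $\gamma$ satisfies $\operatorname{Tr}h\gamma<\infty$. Put $\mathcal D=\operatorname{Tr}h\gamma-TS(\Gamma)-F_{\rm id}$. Then $\mathcal D\ge0$. The following hold for fixed $R,E>0$, with errors uniform in $\Gamma$.*

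*(a) $\operatorname{Tr}K\gamma\le\mathcal D+2T\operatorname{Tr}Kh^{-1}$ for every finite-rank $K$ with $0\le K\le h/2$.*

*(b) $\operatorname{Tr}\big(p\cdot1_{\{|x|<R\}}\,p\,\gamma\big)\le8\mathcal D+o(N)$.*

*(c) Both $\|Q_E(\gamma-\gamma_{\rm th})Q_E\|_{\rm tr}$ and $\operatorname{Tr}\big(|\widehat{Q_E}-\operatorname{Tr}Q_E\gamma_{\rm th}|\,\Gamma\big)$ are at most $2\mathcal D/E+o(N)$.*

*Proof.* For $K\le h/2$ let $\Omega(K)=-T\operatorname{Tr}\log(1-e^{-(h+\sigma-K)/T})$. The Gibbs variational principle on Fock space, together with $\sigma n\le\sigma N$, gives
$$\operatorname{Tr}O\Gamma\le\mathcal D-\Omega(0)+T\log\operatorname{Tr}e^{-(\widehat{h+\sigma}-O)/T} \tag{8}$$
for the observables $O$ used below. In particular,
$$\operatorname{Tr}K\gamma\le\mathcal D+\Omega(K)-\Omega(0),$$
and $K=0$ gives $\mathcal D\ge0$.

(a) Use $(e^{x/T}-1)^{-1}\le T/x$ and operator monotonicity of the inverse. For $0\le s\le1$ they give
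$$\tfrac d{ds}\Omega(sK)=\operatorname{Tr}K\big(e^{(h+\sigma-sK)/T}-1\big)^{-1}\le2T\operatorname{Tr}Kh^{-1}.$$

(b) In this part take $E=N^{2/5}$. We have $p\cdot1_{\{|x|<R\}}p\le4K+4K'$, where
$$K=\tfrac12P_E\,p\cdot1_{\{|x|<R\}}\,p\,P_E,\qquad K'=\tfrac12hQ_E .$$
Since $E/T\ge cN^{1/15}$, we have $\Omega(K')-\Omega(0)\to0$.

Each component of $ph^{-1/2}$ is a contraction mapping $\operatorname{Ran}P_E$ into $\operatorname{Ran}P_{E+2}$. Also $P_E(x,x)\le e\cdot e^{-h/E}(x,x)\le CE^{3/2}$. Hence
$$T\operatorname{Tr}Kh^{-1}\le C_RTE^{3/2}\le C_RN^{14/15},$$
and (a) finishes the proof.

(c) Let $K=Q_EKQ_E$ be self-adjoint with $\|K\|\le E/2$, so that $\pm K\le h/2$. Duhamel's formula and Hölder's inequality give, for $0\le s\le1$,
$$\tfrac{d^2}{ds^2}\operatorname{Tr}e^{-\tau(h-sK)}\le\tau^2\|K\|^2\operatorname{Tr}e^{-\tau h/2}\le\|K\|^2/\tau .$$
Insert this into $\Omega(sK)=T\sum_{k\ge1}k^{-1}\operatorname{Tr}e^{-k(h+\sigma-sK)/T}$. We obtain
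$$\Omega(K)-\Omega(0)\le\operatorname{Tr}K\gamma_{\rm th}+T^2\|K\|^2. \tag{9}$$
Since $T^2=o(N)$, the supremum over $K$ gives the first bound.

For the second, take $K=EQ_E/2$ and $O=|\widehat K-\operatorname{Tr}K\gamma_{\rm th}|$ in (8). This $O$ commutes with $\widehat{h+\sigma}$. From $e^{|x|}\le e^x+e^{-x}$ and (9) for $\pm K$, we get $\operatorname{Tr}O\Gamma\le\mathcal D+T^2\|K\|^2+T\log2$. ∎

## 5. A priori estimates with absorption

### 5.1 The modulated free energy

In case (F) put $h_t=U_thU_t^*$. If $\kappa=1$, then $h_t=h$ and we set $\alpha=1$. If $\kappa=0$, then
$$h_t=p^2+(x-2tp)^2=\alpha p^2-2t(x\cdot p+p\cdot x)+|x|^2,\qquad\alpha=1+4t^2 .$$
In case (E) put $h_t=1-\Delta$ and $\alpha=1$, and set $T=F_{\rm id}=0$. In all cases $1-\Delta\le2h_t$.

Let $M(t)=\widehat{h_t}+\alpha V$. For $\Gamma\ge0$ on $\mathcal H_n$, not necessarily normalized, put $S(\Gamma)=-\operatorname{Tr}\Gamma\log(\Gamma/\operatorname{Tr}\Gamma)$ and
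$$\mathcal E_t(\Gamma)=\operatorname{Tr}\Gamma+\frac1N\Big(\operatorname{Tr}(M(t)-F_{\rm id})\Gamma-TS(\Gamma)\Big).$$
This functional is homogeneous of degree one. It satisfies $\mathcal E_t(\Gamma)\ge\operatorname{Tr}\Gamma+N^{-1}\operatorname{Tr}\alpha V\Gamma$, because $\mathcal D\ge0$. By hypothesis, $\mathcal E_0(\Gamma_N)\le C$.

Take a countable subset of $C_c^\infty(\mathbb R^3)$ that is dense in Schwartz space, and orthonormalize it in $H^{-1}$. Call the resulting sequence $(\phi_i)$. Then
$$K_m:=\sum_{i\le m}|\phi_i\rangle\langle\phi_i|\le1-\Delta,\qquad\langle u,K_mu\rangle\uparrow\|u\|_{H^1}^2\in[0,\infty]\quad(u\in L^2).$$
For $0\le t\le t_*$ we claim
$$e_R(\Gamma)\le C_R\,\mathcal E_t(\Gamma),\qquad N^{-1}\operatorname{Tr}\widehat{K_m}\Gamma\le C\,\mathcal E_t(\Gamma)\quad\text{for }N\ge N_0(m), \tag{10}$$
with $C$ independent of $m$.

In case (E) this is immediate. In case (F), the second bound is Lemma 5(a), conjugated by $U_t$, with $K=K_m/4$; note that $\operatorname{Tr}K_mh_t^{-1}\le2m$. For $\kappa=1$ the first bound follows from Lemma 5(b). For $\kappa=0$ it follows from the same lemma and $h_t=\Upsilon h\Upsilon^*$, where
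$$(\Upsilon u)(x)=\alpha^{-3/4}e^{it|x|^2/\alpha}u(x/\sqrt\alpha),\qquad\|\nabla\Upsilon u\|_{L^2(|x|<R)}\le\|\nabla u\|_{L^2(|x|<R)}+R\|u\| .$$

### 5.2 The absorbing evolution

For $I=(i_1,\dots,i_k)$ let $B_I=B(\phi_{i_1})\cdots B(\phi_{i_k})$. Fix $m$, and define on $\mathcal H_N$
$$G=\sum_{I\in\{1,\dots,m\}^4}B_I^*B_I,\qquad\mathcal K=\widehat{K_m}/N .$$
Sums over $I$ in this section have this range. Lemma 4(a) and the canonical commutation relations give, as $N\to\infty$,
$$\|G-\mathcal K^4\|\to0,\qquad\Big\|N^{-1}\sum_IB_I^*\widehat{K_m}B_I-\mathcal K^5\Big\|\to0. \tag{11}$$

For $0\le\delta\le1$, let $Z_\delta(t,s)$ be the contractive propagator of $H(t)-i\delta G$, and put
$$\Gamma^\delta(t)=Z_\delta(t,0)\Gamma_NZ_\delta(t,0)^* .$$
Thus $\Gamma^0(t)=\Gamma_N(t)$. The operators $G$ and $\widehat W$ are bounded on $\mathcal Q_N$. In the interaction picture with respect to $H-\widehat W$, solutions are therefore $C^1$ with values in $\mathcal Q_N$. This justifies the differentiations below.

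**Proposition 6.** *There is $C$, independent of $m,\delta,N$, such that for $N\ge N_0(m)$, $0\le\delta\le1$ and $0\le t\le t_*$,*
$$\mathcal E_t(\Gamma^\delta(t))\le C,\qquad\delta\int_0^{t_*}\operatorname{Tr}\mathcal K^5\Gamma^\delta(s)\,ds\le C,\qquad\|\Gamma^\delta(t)-\Gamma_N(t)\|_{\rm tr}\le C\delta^{1/10}.$$

*Proof.* Write $\Gamma=\Gamma^\delta(t)$ and $\Gamma_I=B_I\Gamma B_I^*$. Then $\frac d{dt}\operatorname{Tr}\Gamma=-2\delta\sum_I\operatorname{Tr}\Gamma_I$.

*Energy.* In case (E), and when $\kappa=1$, the flow of $H-\widehat W$ conserves $M$. In the remaining case $v$ is Lipschitz and compactly supported, so the virial identity holds on $\mathcal Q_N$. It gives
$$\partial_tM+i[-\widehat\Delta+V,M]=8tV+4t\sum_{i<j}(x_i-x_j)\cdot\nabla v_N(x_i-x_j)\le2\alpha V .$$
This is the only use of the monotonicity of $v$.

The commutator $i[W,h_t]$ is of first order with compactly supported coefficients. By (10), it contributes at most $CN\mathcal E_t(\Gamma)$.

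By Lemma 4 with $\varepsilon$ fixed and the Leibniz rule, $[B_I,M(t)]$ is a bounded form for $\|\cdot\|_{(R)}$, uniformly in $N$, with $R=R(m)$. By (10),
$$\Big|\operatorname{Re}\operatorname{Tr}GM\Gamma-\sum_I\operatorname{Tr}M\Gamma_I\Big|\le C_m\mathcal E_t(\Gamma).$$
Together these estimates give
$$\tfrac d{dt}\operatorname{Tr}M\Gamma\le(CN+C_m)\,\mathcal E_t(\Gamma)-2\delta\sum_I\operatorname{Tr}M\Gamma_I. \tag{12}$$

*Entropy.* Write $\Gamma=\sum_r|\psi_r(t)\rangle\langle\psi_r(t)|$ with finitely many linearly independent solutions $\psi_r$. They remain independent because $Z_\delta$ is invertible.

Let $\mathsf A$ and $\mathsf A_I$ be the Gram matrices of $(\psi_r)$ and $(B_I\psi_r)$. They have the same nonzero eigenvalues as $\Gamma$ and $\Gamma_I$. Moreover,
$$\dot{\mathsf A}=-2\delta\sum_I\mathsf A_I,\qquad0\le\mathsf A_I\le C_m\mathsf A .$$
Put $\tau=\operatorname{Tr}\Gamma$ and $\tau_I=\operatorname{Tr}\Gamma_I$. Operator monotonicity of the logarithm gives
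$$\tfrac d{dt}S(\Gamma)=2\delta\sum_I\operatorname{Tr}\mathsf A_I\log\frac{\mathsf A}\tau\ge-2\delta\sum_I\Big(S(\Gamma_I)+\tau_I\log\frac{C_m\tau}{\tau_I}\Big)\ge-2\delta\sum_IS(\Gamma_I)-C_m'\tau. \tag{13}$$

Since $T/N\to0$, (12) and (13) give, for $N\ge N_0(m)$,
$$\tfrac d{dt}\mathcal E_t(\Gamma)+2\delta\sum_I\mathcal E_t(\Gamma_I)\le C\,\mathcal E_t(\Gamma).$$
Gronwall's lemma bounds both $\mathcal E_t(\Gamma)$ and $\delta\int_0^{t_*}\sum_I\mathcal E_t(\Gamma_I)\,dt$. With (10) and (11), this proves the first two claims.

*Comparison.* By the second claim, (11) and Hölder's inequality,
$$\int_0^{t_*}\operatorname{Tr}G\Gamma^\delta(s)\,ds\le C\delta^{-4/5}.$$
Put $X_\delta(t)=Z_\delta(t,0)\Gamma_N^{1/2}$. Duhamel's formula gives
$$\partial_\delta X_\delta(t)=-\int_0^tZ_\delta(t,s)GX_\delta(s)\,ds .$$
For a Hilbert–Schmidt operator $Y$, differentiating $\|Z_\delta(t,s)^*Y\|_{\rm HS}^2$ in $s$ yields the Kato-type smoothing bound
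$$2\delta\int_0^t\|G^{1/2}Z_\delta(t,s)^*Y\|_{\rm HS}^2\,ds\le\|Y\|_{\rm HS}^2 .$$
By duality and Cauchy–Schwarz, $\|\partial_\delta X_\delta(t)\|_{\rm HS}\le C\delta^{-1/2}\delta^{-2/5}$. Integrating in $\delta$ gives $\|X_\delta(t)-X_0(t)\|_{\rm HS}\le C\delta^{1/10}$. This implies the third claim. ∎

## 6. The limiting equation

Assume $\Gamma_N\rightsquigarrow\mu_0$. For multi-indices $I,J$ of equal length $k\ge0$ put
$$O=B_J^*B_I,\qquad q(u)=\prod_{r=1}^k\overline{\langle\phi_{j_r},u\rangle}\,\langle\phi_{i_r},u\rangle .$$
By Stone–Weierstrass, these monomials span a dense subspace of the phase-invariant continuous functions on $\mathfrak B$. We have
$$\tfrac d{dt}\operatorname{Tr}O\Gamma^\delta=-i\operatorname{Tr}[O,H(t)]\Gamma^\delta-\delta\operatorname{Tr}(OG+GO)\Gamma^\delta. \tag{14}$$
The right side is bounded uniformly in $N$, by Lemma 4, (10) and Proposition 6.

By Arzelà–Ascoli and a diagonal argument, pass to a subsequence along which all $\operatorname{Tr}O\Gamma^\delta(t)$ converge uniformly in $t$. We do this for all $m$ and all $\delta\in\{0,1,\frac12,\frac13,\dots\}$. Lemma 4(a) and the de Finetti theorem then give
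$$\Gamma^\delta(t)\rightsquigarrow\mu_t^{\delta,m},\qquad\Gamma_N(t)\rightsquigarrow\mu_t .$$
These measures are weakly continuous in $t$ and equal $\mu_0$ at $t=0$.

Put $\mathcal G_m(u)=\langle u,K_mu\rangle^4$. Proposition 6, (10) and monotone convergence give
$$\int\|u\|_{H^1}^2d\mu_t^{\delta,m}\le C,\qquad\delta\int_0^{t_*}\!\!\int\mathcal G_m^{5/4}\,d\mu_t^{\delta,m}dt\le C,\qquad\Big|\int q\,d(\mu_t^{\delta,m}-\mu_t)\Big|\le C_q\delta^{1/10}. \tag{15}$$
In case (F), Lemma 5(a) with $K=hP_E/2$ also gives $\int\langle u,hu\rangle\,d\mu_0<\infty$. So $\mu_0$ is concentrated on the energy space in all cases.

For $u\in H^1$ let $b_t(u)$ be the distribution $-i(L(t)u+8\pi a|u|^2u)$. Let $b_t\cdot\nabla q$ be the derivative of $q$ in this direction.

**Lemma 7.** *For every monomial $q$ as above,*
$$\int q\,d\mu_t^{\delta,m}-\int q\,d\mu_0=\int_0^t\!\!\int\big(b_s\cdot\nabla q-2\delta\mathcal G_mq\big)\,d\mu_s^{\delta,m}\,ds. \tag{16}$$

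*Proof.* We pass to the limit in (14). The last term converges to $-2\delta\int\mathcal G_mq\,d\mu_t^{\delta,m}$, by Lemma 4(a) and normal ordering.

Expand $[O,H]$ by the Leibniz rule and apply Lemma 4(c) to each of the $2k$ terms. Since $e_R(\Gamma^\delta)\le C_R$, the total error is $C\varepsilon^{1/2}+o(1)$. All remaining operators are uniformly bounded at fixed $\varepsilon$, so we may replace each $B$ by $A$. The terms containing $A(L(t)\phi)$ converge to the linear part of $\int b_t\cdot\nabla q\,d\mu_t^{\delta,m}$.

The term containing $A_\varepsilon(\phi_{i_r})$ equals $\operatorname{Tr}K(\Gamma^\delta)^{(k+1)}+O_\varepsilon(1/N)$, where
$$K=\big(|\phi_{j_1}\otimes\dots\otimes\phi_{j_k}\rangle\langle\phi_{i_1}\otimes\dots\otimes\phi_{i_k}|\otimes1\big)\,\eta_\varepsilon(x_r-x_{k+1}).$$
This operator is not compact, but $K=K\chi(x_{k+1})$ for some $\chi\in C_c^\infty$. The operator $K\,1(|p_{k+1}|\le\Lambda)\,\chi(x_{k+1})$ is Hilbert–Schmidt. Its expectation differs from that of $K$ by $O_\varepsilon(1/\Lambda)$, uniformly in $N$, by the local kinetic energy bound.

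Let $N\to\infty$ and then $\Lambda\to\infty$. We obtain the integral of $q$ with the factor $\langle\phi_{i_r},u\rangle$ replaced by $\langle\phi_{i_r},(\eta_\varepsilon*|u|^2)u\rangle$. The adjoint terms are treated in the same way.

Finally, for $u\in\mathfrak B\cap H^1$, interpolation between $L^2$ and $L^6$ gives
$$\big|\langle\phi,(\eta_\varepsilon*|u|^2-|u|^2)u\rangle\big|\le\|\eta_\varepsilon*(\overline\phi u)-\overline\phi u\|_3\,\|u\|_3^2\le C\varepsilon^{1/2}\|u\|_{H^1}^2 .$$
By (15) we may let $\varepsilon\to0$. ∎

**The limit $m\to\infty$.** Fix $\delta>0$. We have
$$|b_t\cdot\nabla q|\le C_q(1+\|u\|_3^3)\le C_q(1+\|u\|_{H^1}^{3/2}).$$
By (15) and (16), the functions $t\mapsto\int q\,d\mu_t^{\delta,m}$ are equicontinuous. Along a subsequence, $\mu_t^{\delta,m}\to\mu_t^\delta$ weakly for every $t$. The first and third bounds in (15) persist.

By Rellich's theorem, $b_t\cdot\nabla q$ is continuous on each compact set $\{u\in\mathfrak B:\|u\|_{H^1}\le\Lambda\}$. It is uniformly integrable by (15). Hence the drift term in (16) converges.

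Along a further subsequence, the measures $2\delta\mathcal G_m\,d\mu_t^{\delta,m}dt$ converge weakly on $[0,t_*]\times\mathfrak B$ to a phase-invariant measure $\varrho$. By (15) and Hölder's inequality,
$$\Big|\int\chi\,d\varrho\Big|\le C\|\chi\|_{L^5(d\mu_t^\delta dt)}\qquad\text{for all continuous }\chi .$$
Hence $d\varrho=\rho\,d\mu_t^\delta dt$ for a finite, nonnegative, integrable Borel function $\rho(t,u)$. The functions $\mathcal G_m$ are continuous and increase with $m$, so
$$\rho(t,u)\ge2\delta\|u\|_{H^1}^8\qquad d\mu_t^\delta dt\text{-almost everywhere}. \tag{17}$$
We arrive at
$$\int q\,d\mu_t^\delta-\int q\,d\mu_0=\int_0^t\!\!\int(b_s\cdot\nabla q-\rho q)\,d\mu_s^\delta\,ds. \tag{18}$$

For monomials with $|I|\ne|J|$, all terms in (18) vanish by phase invariance. By polynomial approximation, (18) therefore holds for every $C^1$ function of finitely many coordinates $\operatorname{Re}\langle\phi_i,u\rangle$, $\operatorname{Im}\langle\phi_i,u\rangle$.

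## 7. Proof of Theorem 3

We use the superposition principle of Ambrosio and Trevisan [AT, Theorem 7.1].

> Let $(\nu_t)_{0\le t\le t_*}$ be a weakly continuous family of probability measures on $\mathbb R^\infty$. Let $c_t$ be a Borel vector field with $\int_0^{t_*}\!\int|c^i_t|\,d\nu_tdt<\infty$ for every $i$. Suppose that $\frac d{dt}\int\Theta\,d\nu_t=\int c_t\cdot\nabla\Theta\,d\nu_t$ for all bounded cylindrical $C^1$ functions $\Theta$ with bounded gradient. Then the $\nu_t$ are the time marginals of a probability measure on componentwise absolutely continuous solutions of $\dot y=c_t(y)$.

To accommodate the loss term in (18), we lift the equation to a cone, in the spirit of [BCF].

Identify $\mathfrak B$ with a compact subset of $\mathbb R^\infty$ through the coordinates above. Let $\nu_t$ be the image of $e^{-z}dz\otimes\mu_t^\delta$, $z>0$, under $(z,u)\mapsto(z,zu)$, plus the mass $1-\mu_t^\delta(\mathfrak B)$ at the origin. Define
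$$c_t(z,zu)=\big(-\rho(t,u),\ zb_t(u)-\rho(t,u)u\big)\qquad(z>0,\ u\in\mathfrak B\cap H^1),$$
and $c_t=0$ elsewhere. Its components are integrable.

Let $\Theta$ be a test function. We may subtract a constant so that $\Theta(0)=0$. Integration by parts gives
$$q(u):=\int_0^\infty\Theta(z,zu)e^{-z}dz=\int_0^\infty\frac d{dz}\big[\Theta(z,zu)\big]e^{-z}dz .$$
Thus (18) for this $q$ is exactly the continuity equation for $(\nu_t,c_t)$, and the superposition principle applies.

Almost every resulting path stays in the closed cone $\{(z,zu):z\ge0,\ u\in\mathfrak B\}$. Its coordinate $z(t)$ is nonincreasing, $z(0)>0$, and $u(0)$ has law $\mu_0$. As long as $z(t)>0$, the quotient rule gives, in each coordinate,
$$\dot z=-\rho(t,u),\qquad\dot u=b_t(u).$$
By (17), on this time interval,
$$2\delta\int_0^t\|u(s)\|_{H^1}^8ds\le z(0)<\infty .$$
In particular, $Wu+8\pi a|u|^2u\in L^1_tL^2_x$. The span of the $\phi_i$ is a core for $-\Delta+\kappa|x|^2$, so $u$ satisfies the Duhamel form of (1).

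Compare $u$ with $\tilde u(t)=\mathrm{GP}_t(u(0))$. Both belong to $L^8_tL^4_x$. Take a short interval $\mathcal I$ at whose left endpoint they agree, and put $\mathcal X=L^\infty_{\mathcal I}L^2_x\cap L^{8/3}_{\mathcal I}L^4_x$. The local-in-time Strichartz estimates for $U_t$ [C], with the nonlinearity placed in $L^{8/5}_{\mathcal I}L^{4/3}_x$, give
$$\|u-\tilde u\|_{\mathcal X}\le C\big(|\mathcal I|+\|u\|_{L^8_{\mathcal I}L^4_x}^2+\|\tilde u\|_{L^8_{\mathcal I}L^4_x}^2\big)\|u-\tilde u\|_{\mathcal X}.$$
Subdividing time shows that $u(t)=\tilde u(t)$ whenever $z(t)>0$.

For every Borel set $\mathcal A\subset\mathfrak B$ we therefore have
$$\mu_t^\delta(\mathcal A)=\mathbb P\big(z(t)>0,\ u(t)\in\mathcal A\big)\le\big((\mathrm{GP}_t)_\#\mu_0\big)(\mathcal A).$$
By the third bound in (15), $\mu_t^\delta\to\mu_t$ weakly as $\delta\to0$. Hence $\mu_t\le(\mathrm{GP}_t)_\#\mu_0$. Both are probability measures, so they are equal.

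The limit does not depend on the subsequence chosen in Section 6, and the convergence there was uniform in $t$. This proves Theorem 3. ∎

## 8. Proofs of Theorems 1 and 2

**The initial measure.** Let $\Gamma_N\rightsquigarrow\mu_0$ along a subsequence. Then $\int|u\rangle\langle u|\,d\mu_0=|\varphi\rangle\langle\varphi|$. So $\mu_0$ is concentrated on $\mathbb C\varphi$, and $\int\|u\|^2d\mu_0=\|\varphi\|^2$.

In Theorem 2 this forces $\|u\|=1$ almost surely.

In Theorem 1, use $\widehat{P_E}=N-\widehat{Q_E}$ and $\operatorname{Tr}Q_E\gamma_{\rm th}=(1-g)N+o(N)$. Lemma 5(c) gives
$$\int(\|P_Eu\|^2-g)^2d\mu_0=\lim_N\operatorname{Tr}\big(\widehat{P_E}/N-g\big)^2\Gamma_N\le C/E .$$
Hence $\|u\|^2=g$ almost surely, and $\|\varphi\|^2=g$.

In both cases $\mu_0$ is the uniform measure on $\{e^{i\theta}\varphi\}$. By Theorem 3, $\varphi$ lies in the energy space, and for $t_N\to t$,
$$\gamma_N(t_N)/N\to|\varphi_t\rangle\langle\varphi_t|\quad\text{weakly}. \tag{19}$$
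In Theorem 2 both sides are positive with trace one, so the convergence holds in trace norm. This proves Theorem 2.

**The thermal cloud.** In the setting of Theorem 1, put
$$\tilde\gamma_N=U_{t_N}^*\gamma_N(t_N)U_{t_N},\qquad D_N=(\tilde\gamma_N-\gamma_{\rm th})/N,\qquad w=U_t^*\varphi_t .$$
By (19) and $\|\gamma_{\rm th}\|\le T$, we have $D_N\to|w\rangle\langle w|$ weakly.

By Proposition 6 with $\delta=0$, $\tilde\gamma_N$ is the one-particle density matrix of a state with $\mathcal D\le CN$. Lemma 5(c) yields
$$\limsup_N\|Q_ED_NQ_E\|_{\rm tr}\le C/E. \tag{20}$$
Since $0\le\tilde\gamma_N\le N$, it follows that
$$\|P_ED_NQ_{E'}\|_{\rm tr}\le\operatorname{rank}(P_E)\Big(\|Q_{E'}\tilde\gamma_NQ_{E'}/N\|^{1/2}+T/N\Big)\le C_E(E')^{-1/2}+o(1).$$
The finite-dimensional block $P_ED_NP_{E'}$ converges in trace norm. Letting $E'\to\infty$ shows that $P_ED_N\to P_E|w\rangle\langle w|$ in trace norm. With its adjoint and (20), this gives
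$$\limsup_N\big\|D_N-|w\rangle\langle w|\big\|_{\rm tr}\le C/E+\|Q_Ew\|^2 .$$
The right side tends to zero as $E\to\infty$. Since $t_N\to t$ was arbitrary and $t\mapsto U_t^*\varphi_t$ is continuous in $L^2$, the convergence is uniform on $[0,t_*]$. This proves Theorem 1. ∎
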